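\documentclass{amsart}
\usepackage{amssymb,amsthm}

\def\fm{\mathfrak{m}}
\def\fM{\mathfrak{M}}
\def\fs{\mathfrak{S}}
\def\fz{\mathfrak{Z}}
\def\Z{\mathbb{Z}}
\def\bx{\mathbf{x}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On sums of squares and cubes of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hardy--Littlewood asymptotic formula for sums of four squares of primes fails for at most $(\log N)^{C\log\log\log N}$ admissible integers up to $N$. Earlier methods allow a power of $N$. We also prove the corresponding formula for sums of eight cubes of primes, for every large even integer and with no restriction on the sizes of the primes. Both results come from a refinement of Hua's lemma for sets of small measure.
\end{abstract}

\maketitle

\section{Introduction}

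With $e(x)=\exp(2\pi i x)$, define
\begin{gather*}
R_{k,s}(n)=\sum_{p_1^k+\dots+p_s^k=n}(\log p_1)\cdots(\log p_s),\qquad
C_k(q,a)=\frac1{\phi(q)}\sum_{\substack{h=1\\(h,q)=1}}^q e(ah^k/q),\\
\fs_{k,s}(n)=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^q C_k(q,a)^s e(-an/q).
\end{gather*}
Hua (see \cite{Hua}) found the asymptotic behaviour of $R_{k,s}(n)$ when $s>2^k$. Our subject is the case $s=2^k$ for $k=2$ and $k=3$. Here Hua's lemma just fails to bound the minor arcs, and there is no spare variable to which a pointwise estimate can be applied. The circle method predicts that
\begin{align}
R_{2,4}(n)&\sim\frac{\pi^2}{16}\fs_{2,4}(n)\,n &&(n\equiv4\bmod 24),\label{conj2}\\
R_{3,8}(n)&\sim\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\fs_{3,8}(n)\,n^{5/3} &&(n\equiv0\bmod2).\label{conj3}
\end{align}
Both singular series are bounded away from zero on the classes indicated. For $A>0$ we let $E(N,A)$ be the number of $n\le N$ with $n\equiv4\pmod{24}$ and
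\begin{equation}\label{bad}
\Big|R_{2,4}(n)-\frac{\pi^2}{16}\fs_{2,4}(n)\,n\Big|>\frac{n}{(\log n)^{A}}.
\end{equation}

Most work on four squares has concerned solubility alone. Building on Wooley's treatment of slim exceptional sets \cite{Wooley}, Liu, Wooley and Yu \cite{LWY} showed that $O(N^{3/8+\epsilon})$ admissible integers up to $N$ lack a representation. By means of sieve minorants, Harman and Kumchev \cite{HK} lowered the exponent to $7/20$, and Kumchev and Zhao \cite{KZ} to $11/32$. A minorant does not give \eqref{conj2}, and we know of no earlier method that bounds $E(N,A)$ with an exponent below $3/8$. Very recently Green and Peluse \cite{GP} proved that every large admissible $n$ has a representation. In their solutions $p_1^2+p_2^2$ and $p_3^2+p_4^2$ have unusually many prime factors. As they point out, their method gives neither \eqref{conj2} nor a lower bound of the expected order. We remove the power of $N$ from the exceptional set for \eqref{conj2}.

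\begin{theorem}\label{th1}
For each $A>0$ there is a number $C$ such that, for all large $N$,
\[
E(N,A)\le(\log N)^{C\log\log\log N}.
\]
\end{theorem}

We do not prove \eqref{conj2} for every $n$. For cubes, however, no exceptions remain. Vaughan \cite{V86} established the asymptotic formula for eight cubes of integers. Ding, Li, Liu, Sun and Zhao \cite{DLLSZ} have just shown that every large even $n$ is a sum of eight cubes of primes. They obtain an asymptotic formula when six of the primes lie in ranges shorter by a power of $n$. When all eight have order $n^{1/3}$ their lower bound is $n^{4/3-o(1)}$, against an expected $n^{5/3+o(1)}$. We prove \eqref{conj3} in full.

\begin{theorem}\label{th2}
For each $A>0$ and all large even $n$,
\[
R_{3,8}(n)=\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\fs_{3,8}(n)\,n^{5/3}+O\big(n^{5/3}(\log n)^{-A}\big).
\]
\end{theorem}

Let $\fM(Q)$ be the set of $\alpha\in[0,1]$ such that $|q\alpha-a|\le QP^{-3}$ for some coprime $a,q$ with $1\le q\le Q$, and put $\fm(Q)=[0,1]\setminus\fM(Q)$. Theorem \ref{th2} rests on the following mean value estimate.

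\begin{theorem}\label{th3}
For each $A>0$ and every $B$ that is large enough in terms of $A$,
\[
\int_{\fm((\log P)^B)}\Big|\sum_{p\le P}(\log p)e(\alpha p^3)\Big|^8d\alpha\ll P^5(\log P)^{-A}.
\]
\end{theorem}

All three results use Siegel's theorem and are ineffective.

\section{The method}

Let $k\in\{2,3\}$, let $N$ be large, and set
\begin{gather*}
P=N^{1/k},\qquad L=\log P,\qquad D=\exp(L^{1/4}),\qquad Y=\exp(L^{2/5}),\\
w=\exp(L^{1/10}),\qquad W=\prod_{p\le w}p .
\end{gather*}
The letter $c$ stands for a positive absolute constant whose value may change. The numbers $A,B,\epsilon$ are fixed and positive, and implied constants may depend on them. Both $p$ and $\ell$ denote primes. Functions on $\Z$ are taken to vanish at non-integers. For a finitely supported function $g$ we write
\begin{gather*}
S_k(g;\alpha)=\sum_x g(x)e(\alpha x^k),\qquad \|g\|_r=\Big(P^{-1}\sum_x|g(x)|^r\Big)^{1/r},\\
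\|g\|_{U^s}^{2^s}=P^{-s-1}\sum_{x,h_1,\dots,h_s}\ \prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}g(x+\omega\cdot\mathbf h),
\end{gather*}
where $\mathcal C$ is complex conjugation. For $s\ge2$ the Gowers norm $\|g\|_{U^s}$ satisfies the triangle inequality and is unchanged when $g$ is multiplied by $e(\theta x)$.

We split the primes into three parts. There is at most one real primitive character $\tilde\chi$, of conductor $\tilde q\le w$, whose $L$-function has a real zero $\tilde\beta\ge1-1/(1000\log w)$. If there is none, put $\tilde\chi=0$ and $\tilde\beta=1$. Let $t_0=\lfloor L^{1/10}\rfloor$, let $\omega(r)$ count the prime factors of $r$, and define
\[
\Lambda_W(x)=\frac{W}{\phi(W)}1_{(x,W)=1},\qquad
\lambda(x)=\frac{W}{\phi(W)}\sum_{\substack{r\mid(x,W)\\ \omega(r)\le t_0}}\mu(r).
\]
Let $\rho(x)=\log x$ if $x\le P$ is prime, and $\rho(x)=0$ otherwise. For $1\le x\le P$ put
\begin{align*}
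\rho_1(x)&=\lambda(x)\big(1-\tilde\chi(x)x^{\tilde\beta-1}\big),\\
\rho_2(x)&=\rho(x)1_{x>w}-\Lambda_W(x)\big(1-\tilde\chi(x)x^{\tilde\beta-1}\big),\\
\rho_3(x)&=\rho(x)-\rho_1(x)-\rho_2(x),
\end{align*}
and let the $\rho_j$ vanish elsewhere. In \S\ref{sec5} we verify the following properties.
\begin{itemize}
\item[(i)] $\rho_1$ is a linear combination of characteristic functions of arithmetic progressions in $[1,P]$ with moduli at most $D$. The absolute values of the coefficients have sum at most $D$. Also $\|\rho_1\|_8\ll L^c$.
\item[(ii)] $\rho_2(x)\ll L$, and $\rho_2(x)=0$ unless $(x,W)=1$. There is an absolute $\eta>0$ such that $\|\rho_2\|_{U^s}\ll\exp(-L^{\eta})$ for $s=5,6$.
\item[(iii)] $\|\rho_3\|_8\ll L^{-A}$ for every $A$.
\end{itemize}

The new ingredient, Lemma \ref{main}, deals with $\rho_2$. Let $F$ be a quadratic exponential sum and $d$ a product of $J$ odd primes. The squares occupy about $2^{-J}d$ classes modulo $d$. It follows that the mean of $|F|^4$ over a coset $\alpha+d^{-1}\Z$ is at most about $4^{-J}d$ times the square of the mean of $|F|^2$. The latter mean involves only pairs with $d\mid m^2-m'^2$, and each such difference comes with $2^J$ factorizations. If the coefficients of $F$ have small Gowers norm, these factorizations contribute almost independently. The result is a saving of a power of $2^J$ over Hua's lemma on any set of measure much less than $d^{-2}$. For squares we apply this on the set where the generating function of the exceptional integers is large. For cubes we apply it after differencing once.

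The idea of creating many representations with a modulus having $C\log\log N$ prime factors, and comparing them through a Gowers norm, is that of Green and Peluse \cite{GP}. Related devices occur in \cite{DLLSZ,Sun}. In those papers the divisibility is imposed on the solutions being counted. Here it enters only an upper bound, through an inequality of large sieve type, so that no solution is discarded.

\section{The major arcs}

In \S\S3.1--3.2 we have $k=2$, $N/2<n\le N$ and $n\equiv4\pmod{24}$. Our aim is to evaluate
\[
R^*(n)=\sum_{|\bx|^2=n}\rho_1(x_1)\rho_1(x_2)\rho_1(x_3)\rho_1(x_4).
\]
Let $\mu_\infty$ be surface measure on the sphere $|\bx|^2=n$, divided by $2\sqrt n$. Its total mass is $\pi^2n$. Define measures on $\Z_p^4$ by
\[
\mu_p(U)=\lim_{j\to\infty}p^j\operatorname{vol}\{\bx\in U:|\bx|^2\equiv n\ (\mathrm{mod}\ p^j)\},
\]
and let $\mu_f=\prod_p\mu_p$ on $\widehat\Z^4$. For odd $p$ the mass of $\mu_p$ is $(1-p^{-2})\sum_{p^j\mid n}p^{-j}$, and that of $\mu_2$ is bounded. The points divisible by $p$ have measure $O(p^{-2})$, and Hensel's lemma applies to the others when $p$ is odd. Hence
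\begin{equation}\label{local}
\mu_p(\Z_p^4)=1+O\big((n,p)p^{-2}\big),\qquad \mu_p\{\bx:p\mid x_1x_2x_3x_4\}\ll p^{-1}.
\end{equation}

\subsection{Lattice points on the sphere}

The next lemma is a form of Kloosterman's theorem; compare \cite[Chapter 20]{IK}. We give the proof because we need uniformity in the modulus.

\begin{lemma}\label{kloost}
Let $\mathcal B\subset[0,P]^4$ be a box, let $\xi\in\Z^4$, and let $m\le P^{1/100}$. The number of $\bx\in\mathcal B\cap\Z^4$ with $|\bx|^2=n$ and $\bx\equiv\xi\pmod m$ is
\[
\mu_\infty(\mathcal B)\,\mu_f(\xi+m\widehat\Z^4)+O(P^{2-1/200}).
\]
\end{lemma}

\begin{proof}
Put $\delta=1/100$. Bound the characteristic function of each side of $\mathcal B$ above and below by smooth functions $\psi_i$, supported in $[-2P,2P]$, with variation $O(1)$ and $\psi_i^{(j)}\ll_j P^{j(\delta-1)}$. We can arrange that they differ from it only on intervals of total length $O(P^{1-\delta})$. The main term then changes by $O(P^{2-\delta+\epsilon})$, so it suffices to treat the count weighted by $\prod\psi_i(x_i)$.

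Use the Farey dissection of order $\lfloor P\rfloor$, and write $\alpha=a/q+\beta$. Each arc contains $|\beta|\le1/(2qP)$ and lies in $|\beta|\le1/(qP)$. For given $q$ and $\beta$, the numerators that occur are those for which $\bar a$ lies in a certain interval modulo $q$. By Poisson summation,
\[
\sum_{x\equiv\xi_i\,(m)}\psi_i(x)e(\alpha x^2)=\sum_{u\in\Z}G_i(q,a,u)V_i\big(\beta,u/(qm)\big),
\]
where
\[
G_i=\frac1{qm}\sum_{\substack{x\bmod qm\\x\equiv\xi_i\,(m)}}e\Big(\frac{ax^2}q+\frac{ux}{qm}\Big),\qquad
V_i(\beta,\gamma)=\int\psi_i(y)e(\beta y^2-\gamma y)\,dy.
\]
We have $V_i\ll P(1+P^2|\beta|)^{-1/2}$. Integration by parts shows that the terms with $|\gamma|\ge8P|\beta|+P^{2\delta-1}$ are negligible. Thus only $u\ll P^{3\delta}$ matter, and only $u=0$ matters when $q\le P^{1/2}$ and $|\beta|\le P^{-7/4}$.

Write $q=q_1q_2$, where $q_1\mid(2m)^\infty$ and $(q_2,2m)=1$. By the Chinese remainder theorem, $G_i$ is the product of a factor $O(q_1^{-1/2})$ that depends on $a$ only modulo $q_1$, and a normalized Gauss sum modulo $q_2$. The product of the four Gauss sums is $q_2^{-2}e(b\bar a/q_2)$, with $b$ independent of $a$. We complete the sum over $a$, estimate trivially modulo $q_1$, and use Weil's bound for Kloosterman sums modulo $q_2$. This gives
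\[
\sum_a e(-an/q)\prod_{i=1}^4G_i(q,a,u_i)\ll q^{-3/2+\epsilon}q_1^{1/2}(n,q_2)^{1/2}.
\]
For $1\le X\le P$, the sum of the right side over $q>X$ is $O(X^{-1/2}P^\epsilon)$. So the ranges $q>P^{1/2}$ and $|\beta|>P^{-7/4}$ contribute $O(P^{7/4+12\delta+\epsilon})$.

In the remaining range the sum over $a$ is complete and every $u_i$ is zero. By the same bounds we may extend the sum over $q$ and the integral over $\beta$ to infinity. The resulting singular series and singular integral are $\mu_f(\xi+m\widehat\Z^4)$ and $\int\prod\psi_i\,d\mu_\infty$.
\end{proof}

\subsection{The singular series}

\begin{lemma}\label{model}
For every $A$ we have $R^*(n)=\frac{\pi^2}{16}\fs_{2,4}(n)\,n+O(NL^{-A})$.
\end{lemma}

\begin{proof}
The functions $\lambda$, $\Lambda_W$ and $\tilde\chi$ are periodic, so they extend to $\widehat\Z$. Expand $\lambda$ and $\tilde\chi$ into residue classes as in (i), and remove the factors $x_i^{\tilde\beta-1}$ by partial summation. The common moduli that arise are at most $D^4$. Lemma \ref{kloost} therefore gives
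\begin{equation}\label{expand}
R^*(n)=\sum_{I\subset\{1,2,3,4\}}(-1)^{|I|}\mathfrak J_I\int\prod_{i=1}^4\lambda(x_i)\prod_{i\in I}\tilde\chi(x_i)\,d\mu_f+O(D^{20}P^{2-1/200}),
\end{equation}
where $\mathfrak J_I=\int_{[1,P]^4}\prod_{i\in I}x_i^{\tilde\beta-1}d\mu_\infty$. Note that $\mathfrak J_I\ll N$ and $\mathfrak J_\emptyset=\pi^2n/16+O(P)$.

Put $\nu(x)=\omega((x,W))$. The Bonferroni inequalities give
\begin{equation}\label{brun}
\lambda(x)\ll L\,2^{\nu(x)},\qquad \lambda(x)-\Lambda_W(x)\ll L\,2^{-t_0}4^{\nu(x)}.
\end{equation}
By \eqref{local}, $\int\prod_i4^{\nu(x_i)}d\mu_f\ll L^c$. So we may replace $\lambda$ by $\Lambda_W$ in \eqref{expand}, with an error $O(NL^c2^{-t_0})$.

The integrals are now Euler products. The factor at $p>w$ is $\mu_p(\Z_p^4)$, and the factor at $2$ is bounded. By Hensel's lemma the factor at an odd prime $p\le w$ is
\begin{equation}\label{euler}
(p-1)^{-4}\sum_{a\bmod p}e(-an/p)\prod_{i=1}^4\sum_{h=1}^{p-1}\chi_i(h)e(ah^2/p).
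\end{equation}
Here $\chi_i$ is the Legendre symbol if $i\in I$ and $p\mid\tilde q$, and is principal otherwise.

Suppose that every $\chi_i$ is principal. Then \eqref{euler} is the Euler factor of $\fs_{2,4}(n)$. For $a\ne0$ the inner sums equal $(\frac ap)G_p-1$, where $G_p$ is the quadratic Gauss sum, so this factor is $1+O((n,p)p^{-2})$. When $I=\emptyset$ the factors at all $p\le w$, including $2$, are those of $\fs_{2,4}(n)$. By \eqref{local} the integral is then $\fs_{2,4}(n)+O(L^c/w)$.

Finally let $I\ne\emptyset$ and $\tilde\chi\neq0$. For odd $p\mid\tilde q$ the term $a=0$ in \eqref{euler} vanishes. For $a\neq0$ each inner sum has modulus at most $2\sqrt p$. The factor is thus $O(1/p)$. Since $\tilde q$ is squarefree apart from a divisor of $8$, the integral is $O(L^c\tilde q^{-1/2})$. Now $1-\tilde\beta\le L^{-1/10}$, so Siegel's theorem gives $\tilde q\gg L^B$ for every $B$. The lemma follows.
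\end{proof}

\subsection{Eight cubes}

Now let $k=3$ and $f(\alpha)=S_3(\rho;\alpha)$. The next lemma is standard.

\begin{lemma}\label{cubemajor}
For $n=N$ and fixed $B$ we have
\begin{gather}
\int_{\fM(L^B)}f(\alpha)^8e(-n\alpha)\,d\alpha=\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\fs_{3,8}(n)\,n^{5/3}+O(P^5L^{-B}),\label{maj}\\
\int_{\fM(P^{1/10})\cap\fm(L^B)}|f(\alpha)|^8d\alpha\ll P^5L^{c-B}.\label{prune}
\end{gather}
The second estimate holds for all large real $P$.
\end{lemma}

\begin{proof}
Write $\alpha=a/q+\beta$ with $(a,q)=1$. On $\fM(L^B)$ the Siegel--Walfisz theorem gives
\[
f(\alpha)=C_3(q,a)\int_0^Pe(\beta y^3)\,dy+O\big(P\exp(-L^{1/3})\big).
\]
Here $C_3(q,a)\ll q^{-1/2+\epsilon}$, and the integral is $O(P(1+P^3|\beta|)^{-1/3})$. Completing the singular series and integral gives \eqref{maj}.

Ren \cite[Theorem 1.1]{Ren} proved that, with $V=q(1+X^3|\beta|)$,
\[
\sum_{X<x\le2X}\Lambda(x)e(\alpha x^3)\ll\tau(q)^c(\log X)^c\big(XV^{-1/2}+X^{4/5}+X^{1/2}V^{1/2}\big).
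\]
Summing over dyadic $X$, we find that on $\fM(P^{1/10})$
\[
f(\alpha)\ll PL^cq^{-1/2+\epsilon}(1+P^3|\beta|)^{-1/3}+P^{4/5+\epsilon}.
\]
On $\fm(L^B)$ we have $q(1+P^3|\beta|)>L^B$. The eighth power of the first term is then $O(P^8L^{c-B}q^{-3+\epsilon}(1+P^3|\beta|)^{-5/3})$. Since $\fM(P^{1/10})$ has measure $O(P^{-14/5})$, this yields \eqref{prune}.
\end{proof}

\section{Minor arc estimates}

For a positive integer $d$ and a function $\Phi$ of period $1$, write
\[
\langle\Phi\rangle(\alpha)=\frac1d\sum_{j=1}^d\Phi(\alpha+j/d).
\]
Given a measurable set $\Omega\subset\mathbb R/\Z$, let $\Omega'=\Omega+d^{-1}\Z$. If $\Phi\ge0$, then
\begin{equation}\label{period}
|\Omega'|\le d|\Omega|,\qquad\int_\Omega\Phi\le\int_{\Omega'}\langle\Phi\rangle .
\end{equation}

\begin{lemma}\label{energy}
Let $d$ be squarefree. For each $\ell\mid d$ let $\mathcal R_\ell\subset\Z/\ell\Z$, and suppose that every non-zero class is a difference of two elements of $\mathcal R_\ell$ in at most $r_\ell$ ways. Let $F$ be a trigonometric polynomial whose frequencies lie in $\mathcal R_\ell$ modulo $\ell$ for every $\ell\mid d$. Then
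\[
\langle|F|^4\rangle\le\langle|F|^2\rangle^2\prod_{\ell\mid d}(1+r_\ell).
\]
\end{lemma}

\begin{proof}
Fix $\alpha$. Let $F_y$ be the part of $F(\alpha)$ with frequencies congruent to $y$ modulo $d$. By orthogonality,
\[
\langle|F|^2\rangle=\sum_{y\bmod d}|F_y|^2,\qquad\langle|F|^4\rangle=\sum_{t\bmod d}\Big|\sum_{y\bmod d}F_{y+t}\overline{F_y}\Big|^2.
\]
Fix $d_1\mid d$ and consider those $t$ with $(t,d)=d/d_1$. They lie in distinct reduced classes modulo $d_1$. Define $\gamma(z)\ge0$ by $\gamma(z)^2=\sum_{y\equiv z\,(d_1)}|F_y|^2$. By Cauchy's inequality the inner sum above has modulus at most $\sum_{z\bmod d_1}\gamma(z+t)\gamma(z)$. This sum has at most $\prod_{\ell\mid d_1}r_\ell$ non-zero terms. By Cauchy's inequality again, these $t$ contribute at most
\[
\prod_{\ell\mid d_1}r_\ell\sum_{t,z\bmod d_1}\gamma(z+t)^2\gamma(z)^2=\langle|F|^2\rangle^2\prod_{\ell\mid d_1}r_\ell .
\]
Summing over $d_1$ completes the proof.
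\end{proof}

\subsection{Quadratic sums}

\begin{lemma}\label{main}
Let $1\le H\le P$. For $1\le h\le H$ let $b_h$ be a real function on $\Z$ supported in $[1,2P]$, and put
\[
T(\alpha)=\sum_{h\le H}\Big|\sum_mb_h(m)e(\alpha hm^2)\Big|.
\]
Let $\Omega\subset[0,1]$ be measurable.
\begin{itemize}
\item[(a)] If $K^8=H^{-1}\sum_h\|b_h\|_8^8$, then
\[
\int_\Omega T^4\ll H^3P^2L^c\,(H|\Omega|+1)K^4.
\]
\item[(b)] Let $d\le P$ be a product of $J$ distinct odd primes. Suppose that $|b_h|\le1$, and that $b_h(m)=0$ unless $(hm,d)=1$. If $\Delta=H^{-1}\sum_h\|b_h\|_{U^5}$, then
\[
\int_\Omega T^4\ll H^3P^2L^c\big(d^2H|\Omega|+2^{-J/2}+d^{3/2}\Delta^{1/2}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
In case (a) take $d=1$ and $J=0$. Let $F_h$ be the inner sum in $T$. For $\ell\mid d$ its frequencies are $h$ times non-zero squares modulo $\ell$, and we may assume that $\ell\nmid h$. When $\ell\nmid t$, the congruence $x^2-y^2\equiv t\pmod\ell$ has $\ell-1$ solutions. So Lemma \ref{energy} applies with $r_\ell=(\ell-1)/4$, and
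\[
\kappa:=\prod_{\ell\mid d}(1+r_\ell)\ll4^{-J}dL^3 .
\]
The inequalities of Minkowski and Cauchy now give
\[
\langle T^4\rangle\le\Big(\sum_h\langle|F_h|^4\rangle^{1/4}\Big)^4\le\kappa\Big(\sum_h\langle|F_h|^2\rangle^{1/2}\Big)^4\le\kappa H^2\Big(\sum_h\langle|F_h|^2\rangle\Big)^2.
\]

The mean $\langle|F_h|^2\rangle$ is a sum over pairs with $m^2\equiv m'^2\pmod d$. Since $(m,d)=1$, each prime factor of $d$ divides exactly one of $m\pm m'$. There is thus a unique factorization $d=d_1d_2$ for which $m-m'=d_1u$ and $m+m'=d_2v$ with integers $u,v$. Hence
\[
\sum_h\langle|F_h|^2\rangle=X_0+\sum_{h}\sum_{u\ne0}\sum_{v\ge1}B_h(u,v)e(\alpha dhuv),
\]
where $X_0=\sum_{h,m}b_h(m)^2$ and
\[
B_h(u,v)=\sum_{d_1d_2=d}b_h\Big(\frac{d_2v+d_1u}2\Big)b_h\Big(\frac{d_2v-d_1u}2\Big).
\]
A term of this sum vanishes unless
\begin{equation}\label{support}
|u|\le2P/d_1,\qquad v\le4P/d_2 .
\end{equation}
From \eqref{period}, Parseval's identity and Cauchy's inequality we obtain
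\begin{equation}\label{basic}
\int_\Omega T^4\ll\kappa H^2\big(d|\Omega|X_0^2+\Sigma\big),\qquad
\Sigma=\sum_{h,u,v}\tau_3(h|u|v)B_h(u,v)^2.
\end{equation}
We shall use the bounds $\tau_3(xy)\le\tau_3(x)\tau_3(y)$ and $\sum_{x\le X}\tau_3(x)^2\ll X(\log2X)^8$.

In case (a), H\"older's inequality gives $X_0\ll HPK^2$ and
\[
\sum_{h,u,v}B_h(u,v)^4\le\sum_h\Big(\sum_mb_h(m)^4\Big)^2\ll HP^2K^8 .
\]
By Cauchy's inequality $\Sigma\ll HP^2L^{12}K^4$, and (a) follows from \eqref{basic}.

In case (b) we have $X_0\le2HP$. By \eqref{support} and Cauchy's inequality in $d_1$,
\begin{equation}\label{crude}
\sum_{h,u,v}\tau_3(h|u|v)^2B_h(u,v)^2\ll4^Jd^{-1}HP^2L^{24}.
\end{equation}
We claim that for each $h$
\begin{equation}\label{fine}
\sum_{u,v}B_h(u,v)^2\ll2^Jd^{-1}P^2+4^Jd^2P^2\|b_h\|_{U^5}.
\end{equation}
Expanding the square gives a sum over two factorizations $d=d_1d_2=d_1'd_2'$. By \eqref{support}, the terms with $d_1=d_1'$ contribute $O(2^JP^2/d)$.

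Suppose that $d_1\ne d_1'$, and choose a prime $M\in[20dP,40dP]$. The six linear forms
\[
\tfrac12(d_2v\pm d_1u),\qquad\tfrac12(d_2'v\pm d_1'u),\qquad u,\qquad v
\]
are pairwise independent modulo $M$. Indeed, after the factors $\frac12$ are removed, their determinants are non-zero integers of modulus at most $2d^2$. Attach $b_h$ to each of the first four forms. Attach the characteristic functions of $0<|u|\le2P$ and $1\le v\le4P$ to the last two. Our sum is unchanged if we regard these as functions on $\Z/M\Z$ and sum over $(\Z/M\Z)^2$, because $6dP+4P<M$.

The generalized von Neumann inequality \cite[Theorem 2.3]{GW} states that, for $t$ pairwise independent linear forms over $\Z/M\Z$ and functions of modulus at most $1$, the average of the product is bounded by the $U^{t-1}(\Z/M\Z)$ norm of any one of the functions. Here $t=6$, and the $U^5(\Z/M\Z)$ norm of $b_h$ is at most $\|b_h\|_{U^5}$. So the sum is $O(M^2\|b_h\|_{U^5})$, which proves \eqref{fine}.

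Combining \eqref{crude} and \eqref{fine} by Cauchy's inequality, we get
\[
\Sigma\ll4^Jd^{-1}HP^2L^{12}\big(2^{-J}+d^3\Delta\big)^{1/2}.
\]
The factor $4^Jd^{-1}$ is cancelled by $\kappa$ in \eqref{basic}, and (b) follows.
\end{proof}

Let $g$ be real and supported in $[1,P]$. Part (a), with $H=1$ and $\Omega=[0,1]$, gives
\begin{equation}\label{hua2}
\int_0^1|S_2(g;\alpha)|^4d\alpha\ll P^2L^c\|g\|_8^4 .
\end{equation}

\subsection{Cubic sums}

Throughout this subsection $g$ is real and supported in $[1,P]$, and $S(\alpha)=S_3(g;\alpha)$. With $m=2x+h$ we have $(x+h)^3-x^3=\frac14h(3m^2+h^2)$. Therefore
\begin{equation}\label{diff}
|S(\alpha)|^2\le\sum_xg(x)^2+2T(3\alpha/4),
\end{equation}
where $T$ is formed with $H=P$ and
\begin{equation}\label{bh}
b_h(m)=g\Big(\frac{m+h}2\Big)g\Big(\frac{m-h}2\Big).
\end{equation}
We also need Hooley's theorem \cite{Hooley} that the equation $x_1^3+x_2^3=x_3^3+x_4^3$ has $O(P^{5/3+\epsilon})$ solutions with $1\le x_i\le P$ and $\{x_1,x_2\}\ne\{x_3,x_4\}$.

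\begin{lemma}\label{hua3}
We have $\int_0^1|S|^4\ll P^2\|g\|_8^4$ and $\int_0^1|S|^8\ll P^5L^c\|g\|_8^8$.
\end{lemma}

\begin{proof}
Assume that $\|g\|_8=1$. Let $r(n)$ count the representations $n=x^3+y^3$ with $1\le x,y\le P$. Hooley's theorem and the bound $r(n)\ll P^\epsilon$ give $\sum_{x,y}r(x^3+y^3)^2\ll P^2$. By Cauchy's inequality,
\[
\int_0^1|S|^4\le\sum_{x,y}g(x)^2g(y)^2r(x^3+y^3)\ll P^2 .
\]
Hence the set $\Omega$ on which $|S|>P^{3/4}$ has measure $O(1/P)$, and its complement contributes $O(P^5)$ to the eighth moment. On $\Omega$ we have $|S(\alpha)|^2\ll T(3\alpha/4)$ by \eqref{diff}. Now apply Lemma \ref{main}(a) to the set $\frac34\Omega$, noting that $K\le1$.
\end{proof}

\begin{lemma}\label{small}
If $|g|\le1$, then the set on which $|S(\alpha)|\le P^{3/4}Y$ contributes $O(P^5Y^{-1})$ to $\int_0^1|S|^8$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set on which $|S|>P^{2/3}$. By Lemma \ref{hua3}, $|\Omega|\ll P^{-2/3}$, and the complement of $\Omega$ contributes $O(P^{14/3})$. Since $Y^5\ll\exp(L^{1/2})$, it suffices to prove that
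\begin{equation}\label{fourth}
\int_\Omega|S|^4\ll P^2\exp(-L^{1/2}).
\end{equation}

For $\ell\equiv1\pmod3$ let $\mathcal R_\ell$ be the set of cubes modulo $\ell$. Hasse's bound for the curve $x^3-y^3=t$ allows us to take $r_\ell=\ell/9+O(\sqrt\ell)$ in Lemma \ref{energy}. Thus $1+r_\ell\le\ell/6$ once $\ell$ exceeds some absolute constant. Let $d$ be the product of the first $J=\lceil2L^{1/2}\rceil$ such primes. Then $d\ll P^\epsilon$ and
\[
\langle|S|^4\rangle\le6^{-J}d\,\langle|S|^2\rangle^2 .
\]

The constant term of $\langle|S|^2\rangle$ is at most $P$. The mean square of the remainder is at most the number of solutions of
\[
x_1^3-x_2^3=x_3^3-x_4^3\ne0,\qquad x_1^3\equiv x_2^3\pmod d .
\]
There are $O(3^JP^2/d)$ solutions with $(x_1,x_2)=(x_3,x_4)$, and $O(P^{5/3+\epsilon})$ others by Hooley's theorem. By \eqref{period},
\[
\int_\Omega|S|^4\ll6^{-J}d\big(P^2d|\Omega|+3^JP^2/d+P^{5/3+\epsilon}\big)\ll2^{-J}P^2,
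\]
and \eqref{fourth} follows.
\end{proof}

\begin{lemma}\label{uniform}
Suppose that $|g|\le1$ and $\|g\|_{U^6}\ll\exp(-L^\eta)$. Then $\int_0^1|S|^8\ll P^5L^{-A}$ for every $A$.
\end{lemma}

\begin{proof}
By Lemma \ref{small} we need only consider the set $\Omega$ on which $|S|>P^{3/4}Y$. Lemma \ref{hua3} gives $|\Omega|\ll P^{-1}Y^{-4}$, and on $\Omega$ we have $|S(\alpha)|^2\ll T(3\alpha/4)$.

Let $B$ be large. Let $d$ be the product of the first $J=\lceil B\log L\rceil$ primes exceeding $L^B$, so that $\log d\ll(\log L)^2$. Split the function \eqref{bh} as $b_h'+b_h''$, where $b_h'(m)=b_h(m)1_{(hm,d)=1}$. Then $T\le T'+T''$, in the obvious notation.

The number of pairs $(h,m)$ with $b_h''(m)\ne0$ is $O(P^2JL^{-B})$. So Lemma \ref{main}(a) applies to $T''$ with $K^8\ll JL^{-B}$.

Expanding $1_{(m,d)=1}$ in additive characters shows that $\|b_h'\|_{U^5}\le d\|b_h\|_{U^5}$. An affine change of variable gives $\|b_h\|_{U^5}=\|g(\cdot+h)g\|_{U^5}$, and hence
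\[
\sum_{h\le P}\|b_h\|_{U^5}^{32}\le P\|g\|_{U^6}^{64}.
\]
By H\"older's inequality, Lemma \ref{main}(b) applies to $T'$ with $\Delta\le d\|g\|_{U^6}^2$.

Using both parts of that lemma on the set $\frac34\Omega$, we obtain
\[
\int_\Omega|S|^8\ll P^5L^c\big(d^2Y^{-4}+2^{-J/2}+d^2\exp(-L^\eta)+J^{1/2}L^{-B/2}\big).
\]
This is $O(P^5L^{-A})$ when $B$ is large enough.
\end{proof}

\begin{lemma}\label{prog}
Let $g$ be the characteristic function of an arithmetic progression in $[1,P]$ with modulus $r\le D$. Then
\[
\int_{\fm(P^{1/10})}|S|^8\ll P^5L^cY^{-1}.
\]
\end{lemma}

\begin{proof}
Differencing twice gives
\begin{equation}\label{weyl}
|S(\alpha)|^4\ll P^3+P\Big|\sum_{1\le h,u\le P}\Theta_{h,u}(\alpha)\Big|,\qquad
\Theta_{h,u}(\alpha)=\sum_xe\big(3\alpha hu(2x+h+u)\big).
\end{equation}
Here $x$ runs over a possibly empty progression in $[1,P]$ with modulus $r$, depending on $h$ and $u$. Thus $\Theta_{h,u}\ll\min(P,\|6rhu\alpha\|^{-1})$.

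Let $\alpha\in\fm(Q)$, where $1\le Q\le P$. Dirichlet's theorem provides coprime $a,q$ with $Q<q\le P^3/Q$ and $|\alpha-a/q|\le q^{-2}$. By the usual estimate,
\begin{equation}\label{minsum}
\sum_{j\le6DP^2}\min(P,\|j\alpha\|^{-1})\ll\Big(\frac{DP^2}q+1\Big)(P+qL)\ll\frac{DLP^3}Q .
\end{equation}
In particular $|S|^4\ll P^{4+\epsilon}Q^{-1}$ on $\fm(Q)$. Summing over all $a$ modulo $q$ by orthogonality, we also have
\[
\int_{\fM(2Q)}|S|^2\ll QP^{-3}\sum_{q\le2Q}\#\{x,y\le P:q\mid x^3-y^3\}\ll QP^{-1+\epsilon}.
\]
So $\fM(2Q)\cap\fm(Q)$ contributes $O(P^{5+\epsilon}Q^{-1/2})$ to the eighth moment. A dyadic decomposition shows that $\fM(P)\cap\fm(P^{1/10})$ contributes $O(P^{5-1/20+\epsilon})$.

Now let $\alpha\in\fm(P)$. By \eqref{minsum}, the terms with $\tau(hu)\le Y$ contribute $O(YDLP^3)$ to \eqref{weyl}. Let $\Theta^*$ be the sum of the remaining $\Theta_{h,u}$. If $|S(\alpha)|>P^{3/4}Y$, it follows that $|S(\alpha)|^4\ll P|\Theta^*(\alpha)|$. By Parseval's identity,
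\[
\int_0^1|\Theta^*|^2\le\sum_{\substack{h,u\le P\\\tau(hu)>Y}}\sum_{v\le4P}\tau_3(huv)\le\frac1Y\sum_{h,u,v\le4P}\tau(hu)\tau_3(huv)\ll\frac{P^3L^c}Y .
\]
These $\alpha$ therefore contribute $O(P^5L^cY^{-1})$. Lemma \ref{small} covers the rest.
\end{proof}

\section{The sieve method}\label{sec5}

We now verify (i)--(iii). The divisors $r$ in the definition of $\lambda$ satisfy $r\le w^{t_0}\le\exp(L^{1/5})$. The function $\tilde\chi(x)1_{r\mid x}$ is a signed sum of the characteristic functions of at most $w$ classes modulo $[r,\tilde q]$. For $1\le x\le P$ we have
\[
x^{\tilde\beta-1}=P^{\tilde\beta-1}+(1-\tilde\beta)\int_1^P1_{x\le y}\,y^{\tilde\beta-2}\,dy,
\]
which is a convex combination of characteristic functions of initial segments. Thus $\rho_1$ has an expansion of the kind described in (i), in which the moduli and the sum of the absolute values of the coefficients are $O(Lw^{t_0+1})$. This is less than $D$.

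Since $2^{\nu(x)}\le\tau(x)$, the first bound in \eqref{brun} gives $\|\rho_1\|_8\ll L^c$. The second gives
\[
\rho_3(x)\ll L1_{x\le w}+L\,2^{-t_0}\tau(x)^2,
\]
and (iii) follows.

The first two assertions of (ii) are clear. For the last we use a theorem of Leng \cite{Leng}, which builds on \cite{LSS,TT}, in the form given in \cite[Proposition 4.6]{MTW}. It states that for each $s$ there is an $\eta_s>0$ such that, with our choice of $w$,
\[
\Big\|1_{[1,P]}(x)\Big(\Lambda(x)-\Lambda_W(x)\big(1-\tilde\chi(x)x^{\tilde\beta-1}\big)\Big)\Big\|_{U^s}\ll_s\exp(-L^{\eta_s}).
\]
This function differs from $\rho_2$ by $O(L)$ at $O(P^{1/2})$ points. H\"older's inequality gives $\|g\|_{U^s}\ll_s\|g\|_{2^s}$ for $g$ supported in $[1,P]$. So the difference has $U^s$ norm $O_s(LP^{-2^{-s-1}})$, and (ii) follows.

\section{Proof of Theorem \ref{th1}}

Take $k=2$. Let $\fz$ be the set of $n\in(N/2,N]$ with $n\equiv4\pmod{24}$ that satisfy \eqref{bad}, and suppose that it is not empty. By Lemma \ref{model}, applied with $A+1$ in place of $A$,
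\[
|R_{2,4}(n)-R^*(n)|\gg NL^{-A}\qquad(n\in\fz).
\]
Let $\theta_n$ be the sign of this difference. Write
\[
Z(\alpha)=\sum_{n\in\fz}\theta_ne(-n\alpha),\qquad F_j(\alpha)=S_2(\rho_j;\alpha),\qquad G=|F_1|+|F_2|+|F_3|.
\]
Then
\[
|\fz|NL^{-A}\ll\int_0^1\big((F_1+F_2+F_3)^4-F_1^4\big)Z\,d\alpha\ll\int_0^1(|F_2|+|F_3|)G^3|Z|\,d\alpha .
\]
By \eqref{hua2} and (i)--(iii), we have $\int G^4\ll NL^c$ and $\int|F_3|^4\ll NL^{-4B}$ for every $B$. Let $\Omega$ be the set on which $|Z|>|\fz|L^{-B}$. Parseval's identity gives
\begin{equation}\label{measure}
|\Omega|\le L^{2B}/|\fz| .
\end{equation}

We use H\"older's inequality, together with the bound $|Z|\le|\fz|$ for the term involving $F_3$ and for the integral over $\Omega$. This yields
\[
NL^{-A}\ll NL^{c-B}+(NL^c)^{3/4}\Big(\int_\Omega|F_2|^4\Big)^{1/4}.
\]
Fix $B$ large enough in terms of $A$. We conclude that
\begin{equation}\label{lower}
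\int_\Omega|F_2|^4\gg NL^{-4A-c}.
\end{equation}

Let $d$ be the product of the first $J=\lceil B_1\log L\rceil$ odd primes, where $B_1$ is a constant to be chosen. Then $d\mid W$ and
\[
\log d\ll J\log J\ll\log L\,\log\log L .
\]
By (ii), we may apply Lemma \ref{main}(b) with $H=1$ and $b_1=\rho_2/(cL)$. It gives
\[
\int_\Omega|F_2|^4\ll NL^c\big(d^2|\Omega|+2^{-J/2}+d^{3/2}\exp(-\tfrac12L^\eta)\big).
\]
If $B_1$ is large enough in terms of $A$, the last two terms are negligible in comparison with \eqref{lower}. Hence $|\Omega|\gg d^{-2}L^{-4A-c}$, and \eqref{measure} gives
\[
|\fz|\ll d^2L^{2B+4A+c}\le\exp\big(O(\log L\,\log\log L)\big).
\]
Summing over dyadic ranges proves the theorem. \qed

\section{Proofs of Theorems \ref{th2} and \ref{th3}}

Take $k=3$, so that $f=\sum_{j=1}^3S_3(\rho_j;\cdot)$. By (i), Minkowski's inequality and Lemma \ref{prog},
\[
\int_{\fm(P^{1/10})}|S_3(\rho_1;\alpha)|^8d\alpha\ll D^8P^5L^cY^{-1}\ll P^5L^{-A}.
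\]
By (ii), Lemma \ref{uniform} applies to $\rho_2/(cL)$. By (iii), Lemma \ref{hua3} handles $\rho_3$. Together they give
\[
\int_0^1|S_3(\rho_j;\alpha)|^8d\alpha\ll P^5L^{-A}\qquad(j=2,3).
\]
Therefore $\int_{\fm(P^{1/10})}|f|^8\ll P^5L^{-A}$. Adding \eqref{prune}, with $B\ge A+c$, proves Theorem \ref{th3}.

Finally, take $N=n$. Then
\[
R_{3,8}(n)=\int_0^1f(\alpha)^8e(-n\alpha)\,d\alpha .
\]
We evaluate the integral over $\fM(L^B)$ by \eqref{maj} and bound the integral over $\fm(L^B)$ by Theorem \ref{th3}. This proves Theorem \ref{th2}. \qed

\end{document}
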